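\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem*{idefn}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\V}{\mathbb V}
\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}\newcommand{\cQ}{\mathcal Q}
\newcommand{\gd}{\mathfrak g}\newcommand{\pd}{\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\J}{\langle J\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}
\title[Geroch's multipole conjectures]{Ricci-corrected derivatives\\ and Geroch's multipole conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify stationary, asymptotically flat solutions of Einstein's vacuum
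equations near spatial infinity, in every spacetime dimension at least four.
Such a solution is determined by its multipole moments, and the only constraint
on the moments is that the corresponding linear field converges. In dimension
four the moments are Ricci-corrected derivatives of Hansen's potentials. We
obtain both of Geroch's conjectures, for vacuum and Einstein--Maxwell fields,
with no assumption on the mass and no further symmetry.
\end{abstract}
\maketitle

\section*{Introduction}

Far from its source, a Newtonian potential is described completely by its
multipole moments. These may be prescribed at will, provided that they grow
slowly enough for the multipole series to converge. This paper is about the same
statement in general relativity, where the equations are nonlinear and there are
no preferred coordinates in which to expand.

Geroch~\cite{Ge} defined the moments of a static vacuum field by adding a point
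at spatial infinity, and Hansen~\cite{Ha} extended the definition to stationary
fields. Geroch made two conjectures: the moments determine the field near
infinity, and all moments subject to a suitable convergence condition occur. The
first was proved for nonzero mass by Beig--Simon~\cite{BS1,BS2} and
Kundu~\cite{Ku}, who showed that the field is analytic at infinity;
Simon~\cite{Si} treated Einstein--Maxwell fields. For the second,
B\"ackdahl--Herberthson~\cite{BH} found a necessary growth condition. It is
sufficient for axisymmetric fields, by B\"ackdahl~\cite{Ba}, and for static
fields, by Herberthson~\cite{He}. Friedrich~\cite{Fr} and Ace\~na~\cite{Ac}
characterized static and stationary fields of nonzero mass by the growth of
other data, the `null data', which depend nonlinearly on the moments. As far as
we know, the second conjecture has remained open for general stationary fields.

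Less is known in higher dimensions. Analyticity at infinity holds in odd
spacetime dimensions at least seven~\cite{BC}, moments have been proposed in
dimension five~\cite{HM,TOS}, and a third family of moments appears besides
those of mass and current~\cite{GPR}. We know of no classification there.

We prove three things. First, in every dimension, stationary ends correspond
bijectively to decaying solutions of the linearized equations, modulo gauge and
translation (Theorem~\ref{main}). Second, in spacetime dimension four, the space
of Killing orbits has an analytic conformal completion even when the mass
vanishes. Third, both conjectures hold there in full, for vacuum fields and for
all matter models which reduce to harmonic maps into symmetric spaces
(Theorem~\ref{geroch}). Our starting point is the form of Geroch's definition.

\begin{idefn}
Let $\phi$ be a density of weight $-\frac12$ on a conformal $3$-manifold, choose
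a metric, and let $\pi$ denote the symmetric trace-free part. Set $P_0=\phi$ and
\[
P_{j+1}=\pi\bigl(\nabla P_j+j(\tfrac12-j)\Ric\otimes P_{j-1}\bigr).
\]
The \emph{moments} of $\phi$ at a point are the values of the $P_j$ there.
\end{idefn}

This is the recurrence of Calderbank, Diemer and Sou\v cek~\cite{CDS} for the
Cartan component of their Ricci-corrected derivatives, with the order of the
operator replaced by $\frac12$. Their idea has two parts. The Ricci corrections
make a jet depend only algebraically on the auxiliary choice. On the Cartan
component, the complicated terms then drop out and leave a difference of Casimir
eigenvalues.

Our treatment of the nonlinear field equations resembles the second part. A term which decays
like $r^{-w}$ and has spin $J$ under rotations is given the \emph{order} $w-J$.
In $n$ space dimensions the moments have order $n-2$. Orders add under
multiplication, so every nonlinear term has larger order and drops out of the
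moments. On spherical harmonics of degree $\ell$, the Laplacian multiplies
$r^{-w}$ by the Casimir difference $(w+\ell)(w-\ell-n+2)r^{-2}$. Near the Cartan
component only one of these factors is large, so inversion recovers one
derivative where the equations lose two. The other is recovered by letting the
radius of angular analyticity vary with $r$. Running this estimate inwards from
infinity proves existence, and running it outwards proves that the growth
condition is necessary. The first part of the idea then lets us compute Geroch's
moments in whichever conformal factor is convenient.

The selection rule behind the notion of order goes back to Thorne~\cite{Th} and
Blanchet--Damour~\cite{BD}, and our moments are of Thorne's type.
G\"ursel~\cite{Gu} compared Thorne's moments with Hansen's. Evaluation along
complex null lines is used in~\cite{BH,Fr,He}, and a variable radius of
analyticity is a familiar device~\cite{FT,Ni}. What is new is the pair of
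estimates, uniform in the spin, and the classification which follows from them.

Section~\ref{s1} reduces the equations and section~\ref{s2} describes the linear
multipoles. The two estimates occupy sections~\ref{s3} and~\ref{s4}. We classify
ends in section~\ref{s5}, return to Geroch's moments in section~\ref{s6}, and
give examples in section~\ref{s7}. All results concern a neighbourhood of
infinity: we do not determine which ends bound a regular source or a black hole.

\section{Stationary fields in harmonic coordinates}\label{s1}

Fix $n\geq3$ and $k\geq0$, and put $\nu=n-2$. Give $\V=\R^n\oplus\R^k$ the metric
$\eta$ which is Euclidean on $\R^n$ and diagonal with entries $\pm1$ on $\R^k$.
Greek indices refer to $\V$, and $i,j$ to $\R^n$. Fix also an analytic
pseudo-Riemannian manifold $(N,g_N)$, possibly a point, and an analytic chart
with values in $T_oN$ centred at $o\in N$. The group $O(n)$ acts trivially on
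$\R^k$ and $T_oN$.

A \emph{field} is a smooth function of $y\in\R^n$, defined for large $r=|y|$,
with values in a tensor representation of $O(n)$. Its \emph{rank} is the largest
number of $\R^n$-indices. Fields which agree near infinity are identified. We
write $v=O(r^{-\tau})$ if $|\pd^qv|\leq C_qr^{-\tau-q}$ for all $q$. A field is
\emph{harmonic} if it tends to zero and is killed by the flat Laplacian $\Delta$.

\begin{defn}
An \emph{end} consists of an $\R^k$-invariant metric $g$ on $\{r>R\}\times\R^k$
and an $\R^k$-invariant harmonic map $\Phi$ to $N$, such that $\Ric(g)=\Phi^*g_N$,
and $g-\eta$ and $\Phi$ are $O(r^{-\tau})$ for some $\tau>0$. Two ends are
\emph{equivalent} if they are related near infinity by a change of coordinates
$y^\alpha\mapsto y^\alpha+\zeta^\alpha(y)$, with $\zeta=O(r^{1-\tau})$ for some
$\tau>0$.
\end{defn}

Stationary vacuum fields are the case $k=1$ with $N$ a point. Write
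\[
\gd^{\alpha\beta}=|\det g|^{1/2}g^{\alpha\beta}=\eta^{\alpha\beta}+h^{\alpha\beta},
\qquad u=(h,\Phi),\qquad Z^\alpha=\pd_ih^{\alpha i}.
\]
Since $\dim\V>2$, $h$ determines $g$. The coordinates solve the Laplace equation
of $g$ precisely when $Z=0$, and we then say that the end is in \emph{harmonic
gauge}.

\begin{lemma}\label{red}
There are analytic $O(n)$-equivariant maps $B$, $B'$ with the following properties.

\textup{(i)} When $Z=0$, the field equations are equivalent to
\begin{equation}\label{eq}
\Delta u=\cQ(u):=-h^{ij}\pd_i\pd_ju+B(u)(\pd u,\pd u).
\end{equation}

\textup{(ii)} Any decaying solution of~\eqref{eq} satisfies
$\Delta Z=-h^{ij}\pd_i\pd_jZ+B'(u)(\pd u,\pd Z)$.

\textup{(iii)} Every end is equivalent to one in harmonic gauge, and then
$u=O(r^{-\nu})$. An equivalence between ends in harmonic gauge satisfies
$\gd^{ij}\pd_i\pd_j\zeta=0$ and $\zeta=c+O(r^{-\nu})$, with $c$ constant.
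\end{lemma}
\begin{proof}
(i) The Landau--Lifshitz form of the Einstein tensor $G$ is
\[
2|\det g|\,G^{\alpha\beta}=\gd^{ij}\pd_i\pd_jh^{\alpha\beta}-Y^{\alpha\beta}+\cdots,\quad
Y^{\alpha\beta}=\gd^{\alpha i}\pd_iZ^\beta+\gd^{\beta i}\pd_iZ^\alpha-\gd^{\alpha\beta}\pd_iZ^i,
\]
where the omitted terms are quadratic in $\pd h$ and analytic in $h$. Let~\eqref{eq}
consist of Einstein's equation with $Y$ deleted, together with the unmodified
harmonic map equation.

(ii) The stress tensor of a harmonic map is divergence-free, so the Bianchi
identity gives $\nabla_\alpha(|\det g|^{-1}Y^{\alpha\beta})=0$. The second order
terms in $Z$ reduce to $\gd^{ij}\pd_i\pd_jZ^\beta$, and the others have the
stated form.

(iii) For $\tau\notin\mathbb Z$, $\Delta$ has a bounded right inverse from fields
of size $r^{-\tau-2}$ to fields of size $r^{-\tau}$ in weighted H\"older spaces
on $r\geq R$~\cite{Bar}. For large $R$, a Neumann series and Schauder estimates
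therefore solve $\pd_i(\gd^{ij}\pd_j\zeta^\alpha)=-Z^\alpha$ with
$\zeta=O(r^{1-\tau})$, $0<\tau<1$. This gives harmonic gauge. Now
$u=O(r^{-\tau})$ implies $\Delta u=O(r^{-2\tau-2})$. Hence $u$ is a harmonic field
plus $O(r^{-\tau'})$, for any nonintegral $\tau'\leq2\tau$, and iteration gives
$u=O(r^{-\nu})$. The same iteration applies to $\Delta\zeta=-h^{ij}\pd_i\pd_j\zeta$,
where sublinear growth also allows a constant.
\end{proof}

\section{Spin and linear multipoles}\label{s2}

Choose $H\in\mathfrak{so}(n,\C)$ with eigenvalues $1,0,\ldots,0,-1$ on $\C^n$. The
\emph{spin} of an irreducible $SO(n)$-module is the largest eigenvalue of $H$ on
it, i.e., the first entry of its highest weight. A tensor product of modules of
spins $J_1$ and $J_2$ has components of spin at most $J_1+J_2$. By duality,
their spin is at least $|J_1-J_2|$.

Rotations act on the restriction of a field $v$ to each sphere. Let $v_J$ be the
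part of spin $J$. Let $v_{J,\ell}$ be the part of $v_J$ whose Cartesian
components are spherical harmonics of degree $\ell$. If $v$ has rank at most $s$,
then $v_{J,\ell}=0$ unless $|J-\ell|\leq s$. Since $\pd$ is equivariant,
$(\pd v)_J=\pd(v_J)$. If $v$ is harmonic, then $v_{J,\ell}$ is homogeneous of
degree $-\ell-\nu$, and we put
\[
v^{[d]}=\textstyle\sum_Jv_{J,J+d}\qquad(|d|\leq s).
\]
By orthogonality these series converge near infinity, to harmonic fields.

\begin{defn}
A \emph{linear field} is a harmonic field $u=(h,\Phi)$ with $\pd_ih^{\alpha i}=0$.
It is \emph{pure gauge} if $\Phi=0$ and
\[
h^{\alpha\beta}=(\cK\zeta)^{\alpha\beta}:=\pd^\alpha\zeta^\beta+\pd^\beta\zeta^\alpha
-\eta^{\alpha\beta}\pd_i\zeta^i
\]
for a harmonic field $\zeta$. The space $\cM$ of \emph{multipoles} is the quotient
of the linear fields by the pure gauge fields.
\end{defn}

Thus a multipole is a sequence of moments, one for each $\ell$, which grows at
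most exponentially. Translations of $\R^n$ act linearly on $\cM$. The divergence
preserves spin and lowers homogeneity by one, so each part $u^{[d]}$ of a linear
field is a linear field.

A harmonic field of degree $-\ell-\nu$ is $p(\pd)r^{-\nu}$ for a unique polynomial
$p$ of degree $\ell$ on the null cone of $\C^n$, its \emph{symbol}. The divergence
condition on $h$ says that $p(\xi)\in S^2\xi^\perp$ for null $\xi$, where
$\xi^\perp\subset\V\otimes\C$. We call the trace-free part of the image of
$p(\xi)$ in $S^2(\xi^\perp/\xi)$ the \emph{polarization}.

\begin{lemma}\label{alg}
Let $u=(h,\Phi)$ be a linear field.

\textup{(i)} If the polarization of every homogeneous part of $h$ vanishes, then
$(h,0)$ is pure gauge.

\textup{(ii)} $u^{[d]}$ vanishes for $d<0$ and is pure gauge for $d>0$.

\textup{(iii)} If $u=u^{[d]}$ is pure gauge, then $h=\cK\zeta$ with
$\zeta=\zeta^{[d-1]}$.
\end{lemma}
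\begin{proof}
(i) The symbol of $\cK$ is
$q\mapsto\xi\otimes q+q\otimes\xi-\eta(\xi,q)\,\eta^{-1}$. For null $\xi\neq0$ it
is injective, and its image is the set of elements of $S^2\xi^\perp$ with zero
polarization. So each $p$ is the image of a regular function $q$ on the punctured
cone. The cone is normal, so $q$ is a polynomial. Thus each homogeneous part of
$h$ is $\cK\zeta'$, with $\zeta'$ harmonic and homogeneous of negative degree.

It remains to sum these. Since $\dim\V>2$, the symmetrized derivative of $\zeta'$
is determined algebraically by $\cK\zeta'$. Hence $\pd^2\zeta'$ is a fixed linear
combination of components of $\pd\cK\zeta'$. Euler's identity then bounds $\zeta'$
by $Cr^2|\pd\cK\zeta'|$, and the series converges.

(ii) For $\Phi$ we have $J=\ell$, so only $h$ is in question. Consider an
irreducible module of divergence-free symbols of degree $\ell$ and spin $J$, and
let $p\neq0$ in it satisfy $Hp=Jp$. Then $p$ is killed by the $1$-eigenspace
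$\mathfrak n$ of $\operatorname{ad}H$. Let $H\xi=-\xi\neq0$. The orbit of $\C^*\xi$
under $\exp\mathfrak n$ is dense in the cone, so $p(\xi)\neq0$. Evaluating $Hp=Jp$
at $\xi$ gives
\[
H\cdot p(\xi)=(J-\ell)\,p(\xi).
\]
The eigenvalues of $H$ on $S^2\xi^\perp$ are nonpositive, so $J\leq\ell$. The
eigenvectors with negative eigenvalue lie in the symmetric product of $\xi$ with
$\xi^\perp$. Hence if $J<\ell$, the polarization of $p$ vanishes at $\xi$, and so
everywhere. It then vanishes on the whole module, and (i) applies.

(iii) The operator $\cK$ preserves $J$ and raises $\ell$ by one.
\end{proof}

So every multipole has a representative with $u=u^{[0]}$. This is the Cartan
component referred to in the introduction.

\section{Orders and Green operators}\label{s3}

Put $t=\log r$, $\beta(t)=e^{-t/2}$ and $\J=1+J$. Write $|v(t)|$ for the $L^2$ norm
of $v$ on the sphere of radius $r$, with respect to the probability measure.

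\begin{defn}
A field $v$ has \emph{order} $\sigma\in\R$ if for every $q$ there are $C,A,R$ such
that $|\pd_t^qv_J|\leq CA^Jr^{-J-\sigma}$ for all $J$ and all $r\geq R$.
\end{defn}

A field of order $\sigma$ also has every smaller order. If $v$ is harmonic, then
$v^{[d]}$ has order $\nu+d$, and no larger order unless it vanishes.

On $t\geq0$ we use the \emph{inward weights} and the \emph{outward weights}
\[
w_J=e^{J(t+1-\beta)}\qquad\text{and}\qquad w_J=e^{\min(J,K)(t-1+\beta)}\quad(K\geq0).
\]
Each is nondecreasing in $t$ and $J$, and satisfies $w_{J_1+J_2}\leq w_{J_1}w_{J_2}$.
For any of them, put
\[
\|v\|_\sigma=\sum_J\J^{n^2}\sup_{t\geq0}e^{\sigma t}w_J|v_J|,\qquad
\nn v_\sigma=\sum_{q=0}^2\bigl\|\J^{2-q}\pd_t^qv\bigr\|_\sigma .
\]
Constants below do not depend on $J$ or $K$. If $v$ has order $\sigma$, then the
dilated field $v(Ry)$ has $\nn{\,\cdot\,}_\sigma=O(R^{-\sigma})$ for large $R$.
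Equation~\eqref{eq} is invariant under dilations.

\begin{lemma}\label{prod}
We have $\|v\otimes v'\|_{\sigma+\sigma'}\leq C\|v\|_\sigma\|v'\|_{\sigma'}$ and
$\|r\pd v\|_\sigma+\|r^2\pd^2v\|_\sigma\leq C\nn v_\sigma$. If $\nn u_\nu$ and
$\nn{u'}_\nu$ are small enough, then
\begin{equation}\label{lip}
\|r^2(\cQ(u)-\cQ(u'))\|_{\sigma+\nu}\leq C(\nn u_\nu+\nn{u'}_\nu)\nn{u-u'}_\sigma .
\end{equation}
\end{lemma}
\begin{proof}
Lift $v$ to the function $\kappa\mapsto\kappa^{-1}v(r\kappa e_1)$ on $SO(n)$.
Rotations become left translations, and equivariant pointwise operations remain
pointwise. So it suffices to multiply scalar functions on $SO(n)$. Those of spin
$J$ form a space of dimension at most $C\J^{2m}$, where $m=\frac12\dim SO(n)$.
Their supremum is therefore at most $C\J^m$ times their $L^2$ norm.

Suppose $J_2\leq J_1$. The product $v_{J_1}v'_{J_2}$ has at most $2J_2+1$ spin
components, all of spin at most $J_1+J_2\leq2J_1$. Each has norm at most
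$C\langle J_2\rangle^m|v_{J_1}||v'_{J_2}|$. Since $m+1\leq n^2$, summation gives
the first inequality. The second holds because an angular derivative preserves
$J$ and costs a factor $C\J$.

In particular, the scalar functions with $\|\cdot\|_0$ finite form a Banach
algebra, so we may substitute small $u$ in the power series of $B$.
Now~\eqref{lip} follows term by term.
\end{proof}

It follows that orders add under products, that $\pd$ raises the order by one, and
that equivariant analytic functions may be applied to fields of positive order.
For solutions of the equations below, it suffices to check the definition of order
for $q\leq2$. Indeed, each equation can be solved for $\pd_t^2v$ and then
differentiated, and angular derivatives only change $A$.

\begin{lemma}\label{int}
Let $\chi'=c+b\beta$ with $b,c$ constant. Let $I\subset[0,\infty)$ be an interval
with endpoint $t$, on which $\chi$ is monotone and at most $\chi(t)$. Then
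\[
\int_Ie^{\chi(s)-\chi(t)}\beta(s)\,ds\leq\frac C{1+|b|+|c|}.
\]
Here $C$ is absolute if $bc\geq0$, and otherwise depends only on a bound for $|c|$.
\end{lemma}
\begin{proof}
The integral is at most $\int\beta\leq2$, and we have
$\int_Ie^{\chi(s)-\chi(t)}|\chi'|\,ds\leq1$. If $bc\geq0$, then
$|\chi'|\geq(|b|+|c|)\beta$. If $bc<0$, then $|\chi'|\geq\frac12|b|\beta$ except
where $\frac12|c|\leq|b|\beta\leq2|c|$. This exceptional interval has length at
most $2\log4$, and on it $\beta\leq2|c|/|b|$.
\end{proof}

On spherical harmonics of degree $\ell$ we have the factorization
\begin{equation}\label{cas}
r^2\Delta=(\pd_t-\ell)(\pd_t+\ell+\nu).
\end{equation}
Hence a decaying component $v=v_{J,\ell}$ with $r^2\Delta v=f$ satisfies, for any $T$,
\begin{equation}\label{ode}\begin{split}
z(t)&:=(\pd_t+\ell+\nu)v=-\int_t^\infty e^{\ell(t-s)}f(s)\,ds,\\
v(t)&=e^{(\ell+\nu)(T-t)}v(T)+\int_T^te^{(\ell+\nu)(s-t)}z(s)\,ds.
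\end{split}\end{equation}
Let $\sigma\geq0$ and $F=\sup e^{(\sigma+1/2)t}w_J|f|$. Since $w_J$ is
nondecreasing, we have $e^{\sigma t}w_J|z|\leq CF\beta/\J$. So the last integral
in~\eqref{ode}, multiplied by $e^{\sigma t}w_J$, has norm at most
\begin{equation}\label{bound}
\frac{CF}{\J}\Bigl|\int_T^te^{\chi(s)-\chi(t)}\beta(s)\,ds\Bigr|,\qquad
\chi=(\ell+\nu-\sigma)t-\log w_J .
\end{equation}
The derivatives of $v$ are recovered from $\pd_tv=z-(\ell+\nu)v$ and $\pd_tz=\ell z+f$.

\begin{prop}\label{green}
Let $\sigma\geq0$. With the inward weights, $\Delta$ has a rotation invariant right
inverse $G_\sigma$ such that $\nn{G_\sigma f}_\sigma\leq C\|r^2f\|_{\sigma+1/2}$.
\end{prop}
\begin{proof}
Here $\chi'=c-\frac12J\beta$, where $c=\ell-J+\nu-\sigma$ is bounded. So $\chi$ is
convex. Let $T\in[0,\infty]$ be a point at which it attains its infimum, and
define $G_\sigma$ by~\eqref{ode} with the first term of $v$ omitted. By
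Lemma~\ref{int}, the quantity~\eqref{bound} is at most $CF\J^{-2}$. The first and
second $t$-derivatives are then bounded by $CF\J^{-1}$ and $CF$.
\end{proof}

\begin{prop}\label{exist}
Let $\sigma\geq\nu$. Suppose $u_0$ has order $\nu$ and $r^2(\cQ(u_0)-\Delta u_0)$ has
order $\sigma+\frac12$. Then~\eqref{eq} has a solution $u$ with $u-u_0$ of order
$\sigma$.
\end{prop}
\begin{proof}
After a dilation, both norms of the data are as small as we wish. Since
$\nu\geq\frac12$, \eqref{lip} and Proposition~\ref{green} show that
$v\mapsto G_\sigma(\cQ(u_0+v)-\Delta u_0)$ is a contraction of a small ball for
$\nn{\,\cdot\,}_\sigma$. Add its fixed point to $u_0$. The result is smooth by
elliptic regularity.
\end{proof}

Call a linear equation \emph{admissible} if it has the form
\[
\Delta v=a_2\cdot\pd^2v+a_1\cdot\pd v+a_0\cdot v,
\]
where the dots are equivariant contractions and $a_q$ has order $\nu+2-q$. If $u$
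and $u'$ solve~\eqref{eq} and have order $\nu$, then $u$, $u-u'$ and $Z$ satisfy
admissible equations. The equation $\gd^{ij}\pd_i\pd_j\zeta=0$ is then admissible too.

\begin{prop}\label{adm}
Consider an admissible equation for fields of rank at most $s$, and let
$\sigma\geq0$ with $2\sigma\in\mathbb Z$.

\textup{(i)} If $v$ is a decaying solution of order $\sigma$, there is a unique
harmonic field $v_0=v_0^{[\sigma-\nu]}$ such that $v-v_0$ has order $\sigma+\frac12$.
We call it the \emph{leading term}. It is zero unless $\sigma-\nu$ is an integer in
$[-s,s]$.

\textup{(ii)} Every harmonic field $v_0=v_0^{[\sigma-\nu]}$ is the leading term of a
solution.

\textup{(iii)} A solution of order $\sigma>\nu+s$ vanishes near infinity.
\end{prop}
\begin{proof}
Dilate so that the coefficients are small.

(i) The field $r^2\Delta v$ has order $\sigma+\nu\geq\sigma+1$. So
$v-G_{\sigma+1/2}\Delta v$ is harmonic and has order $\sigma$. Its parts $[d]$ with
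$\nu+d<\sigma$ vanish, and those with $\nu+d>\sigma$ have order $\sigma+\frac12$.

(ii) Solve for $v-v_0$ by a Neumann series, using $G_{\sigma+1/2}$.

(iii) The harmonic field $v-G_\sigma\Delta v$ has order $\sigma>\nu+s$, so it
vanishes. Hence $\nn v_\sigma\leq\frac12\nn v_\sigma<\infty$.
\end{proof}

\section{The decay of high spins}\label{s4}

So far we have only constructed fields with a positive order. We now show that
every end is of this kind. A harmonic tensor field may have components with
$\ell<J$, which decay too slowly. The gauge condition will exclude them.

\begin{prop}\label{apriori}
Let $u$ be an end in harmonic gauge.

\textup{(i)} The field $u$ has order $\nu$.

\textup{(ii)} If $\zeta=O(r^{-\nu})$ is $\V$-valued and $\gd^{ij}\pd_i\pd_j\zeta=0$,
then $\zeta$ has order $\nu-1$.
\end{prop}
\begin{proof}
We use the outward weights, and add $K$ as a subscript to the norms.

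(i) By Lemma~\ref{red}(iii) and a dilation, we may suppose that
$\nn u_{\nu,0}\leq\varepsilon$, with $\varepsilon$ as small as we wish. We claim
that if $\nn u_{\nu,K}$ is small enough, then
\begin{equation}\label{step}
\nn u_{\nu,K+1/2}\leq C\varepsilon+C\nn u_{\nu,K}^2 .
\end{equation}
By induction the norms are then at most $2C\varepsilon$. Letting $K\to\infty$ gives
$|\pd_t^qu_J|\leq Ce^Jr^{-J-\nu}$ for $q\leq2$, as required.

Raising $K$ by $\frac12$ multiplies the weights by at most $e^{t/2}$. Since
$\nu\geq1$, \eqref{lip} gives
\[
\|r^2\Delta u\|_{\nu+1/2,K+1/2}\leq\|r^2\cQ(u)\|_{2\nu,K}\leq C\nn u_{\nu,K}^2 .
\]
Apply~\eqref{ode} and~\eqref{bound} to $u_{J,\ell}$, with $\sigma=\nu$ and the weights
for $K+\frac12$. If $J'=\min(J,K+\frac12)$, then
$\chi'=(\ell-J')+\frac12J'\beta$. There are two cases.

Suppose $\ell\geq J'$. Then $\chi$ is nondecreasing, and we take $T=0$. The first
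term of $v$ in~\eqref{ode} has weighted norm at most $|u_{J,\ell}(0)|$. By
Lemma~\ref{int}, the second has weighted norm at most $CF\J^{-2}$.

Suppose $\ell<J'$. Then $J-2\leq\ell<J'\leq J$, so Lemma~\ref{int} again applies with
a uniform constant. The function $\chi$ increases up to some $T_0\geq0$ and
decreases afterwards. For $t\leq T_0$ we take $T=0$ and obtain the same bounds. For
$t\geq T_0$ we write
\[
u_{J,\ell}=a_\ell\,r^{-\ell-\nu}-\int_t^\infty e^{(\ell+\nu)(s-t)}z(s)\,ds,
\]
with $a_\ell$ independent of $t$. The integral has weighted norm at most $CF\J^{-2}$.

It remains to show that $a_\ell=0$. What we have proved shows that $u_J$ is
$\sum_{\ell<J'}a_\ell r^{-\ell-\nu}$ plus a remainder. The remainder is bounded by a
multiple of $r^{-J'-\nu}$, and its gradient by a multiple of $r^{-J'-\nu-1}$. Since
$Z_J=0$, comparison of homogeneities shows that each $a_\ell r^{-\ell-\nu}$ is a
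linear field. As $\ell<J$, it vanishes by Lemma~\ref{alg}(ii).

In both cases the weighted norm of $u_{J,\ell}$ is at most
$|u_{J,\ell}(0)|+CF\J^{-2}$. The $t$-derivatives are estimated as before, and
summing over $J$ and $\ell$ proves~\eqref{step}.

(ii) Repeat the argument with $\sigma=\nu-1$. Now
$\chi'=(\ell+1-J')+\frac12J'\beta$ and $\ell+1\geq J$, so only the first case occurs.
We obtain
\[
\nn\zeta_{\nu-1,K+1/2}\leq C\nn\zeta_{\nu-1,0}+C\varepsilon\nn\zeta_{\nu-1,K},
\]
and these norms are bounded uniformly in $K$.
\end{proof}

\section{Classification of ends}\label{s5}

Let $u$ be an end in harmonic gauge. By Propositions~\ref{apriori} and~\ref{adm} it
has a leading term $u_0=u_0^{[0]}$, characterized by
\[
|(u-u_0)_J|=o(r^{-J-\nu})\quad\text{for each }J.
\]
Comparing homogeneities in $Z_J=0$ shows that $u_0$ is a linear field.

\begin{defn}
The \emph{multipole} $\mu(u)\in\cM$ is the class of $u_0$.
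\end{defn}

\begin{lemma}\label{change}
Let $u$ and $u'$ be ends in harmonic gauge, related by $y'=y+\zeta$.

\textup{(i)} Suppose $\zeta$ decays and has order $\nu-1+d$, where $d\geq0$, with
leading term $\zeta_0$. Then $|(u'-u-(\cK\zeta_0,0))_J|=o(r^{-J-\nu-d})$ for each $J$.

\textup{(ii)} If $\zeta=c$ is constant, then $\mu(u')$ is the translate of $\mu(u)$
by $c$.
\end{lemma}
\begin{proof}
(i) The transformation law of $\gd$ gives $u'(y+\zeta)=u+(\cK\zeta,0)+e$. Here $e$ is
a power series in $u$ and $\pd\zeta$, whose terms are at least quadratic and contain
$\pd\zeta$. So $e$ has order $2\nu+d$. By Taylor's theorem, $u'(y+\zeta)-u'(y)$ is a
finite sum of terms $\zeta^q\pd^qu'/q!$ with $q\geq1$, plus a remainder which decays
as fast as we wish. The $q$th term has order $\nu+q(\nu+d)$. Finally,
$\cK(\zeta-\zeta_0)$ has order $\nu+d+\frac12$.

(ii) A constant vector has spin at most one, so it has order $-1$. Hence each term
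of the Taylor expansion of $(u-u_0)(y-c)$ has order $\nu+\frac12$. So $u_0'$ is the
part $[0]$ of the linear field $u_0(y-c)$. The other parts are pure gauge, by
Lemma~\ref{alg}(ii).
\end{proof}

\begin{thm}\label{main}
Let $n\geq3$ and $k\geq0$.

\textup{(i)} Equivalent ends in harmonic gauge have the same multipole, up to
translation.

\textup{(ii)} Every element of $\cM$ is the multipole of an end.

\textup{(iii)} Ends with the same multipole are equivalent.

\noindent Hence $\mu$ is an $O(n)$-equivariant bijection from equivalence classes of
ends to orbits of the translation group on $\cM$.
\end{thm}
\begin{proof}
(i) By Lemma~\ref{red}(iii) and Proposition~\ref{apriori}(ii), an equivalence is a
translation composed with a change whose $\zeta$ decays and has order $\nu-1$. Now
apply Lemma~\ref{change}, with $d=0$.

(ii) Choose a representative $u_0=u_0^{[0]}$. Then $\Delta u_0=0$, and $r^2\cQ(u_0)$
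has order $2\nu\geq\nu+1$. Proposition~\ref{exist} gives a solution $u$
of~\eqref{eq} with $u-u_0$ of order $\nu+\frac12$. Since $u_0$ is divergence-free,
$Z$ has order $\nu+\frac32$. But $Z$ has rank one and satisfies an admissible
equation, so $Z=0$ by Proposition~\ref{adm}(iii). Thus $u$ is an end, with leading
term $u_0$.

(iii) Let $\mu(u)=\mu(u')$. The difference $v=u-u'$ satisfies an admissible equation
and has order $\nu$. Suppose it has order $\nu+d$, where $d\in\{0,1,2\}$. We show
that a change of coordinates for $u'$ raises this to $\nu+d+1$.

The leading term $v_0=v_0^{[d]}$ is a linear field. It is pure gauge, by hypothesis
if $d=0$ and by Lemma~\ref{alg}(ii) otherwise. So $v_0=(\cK\zeta_0,0)$ with
$\zeta_0=\zeta_0^{[d-1]}$. By Proposition~\ref{adm}(ii), there is a solution $\zeta$
of $\gd'^{ij}\pd_i\pd_j\zeta=0$ with leading term $\zeta_0$. Express $u'$ in the
coordinates $y+\zeta$. It is still in harmonic gauge, so the new difference $v$ has
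order $\nu$, by Proposition~\ref{apriori}. Lemma~\ref{change}(i) gives
$|v_J|=o(r^{-J-\nu-d})$ for each $J$. Apply Proposition~\ref{adm}(i) successively with
$\sigma=\nu,\nu+\frac12,\ldots,\nu+d+\frac12$. All the leading terms vanish, so $v$
has order $\nu+d+1$.

After three such changes, $v$ has order $\nu+3$. It has rank two, so it vanishes by
Proposition~\ref{adm}(iii).
\end{proof}

\section{Ricci-corrected derivatives at infinity}\label{s6}

In this section $n=3$ and $k=0$. We suppose that $\Phi\mapsto-\Phi$ is an isometry of
$g_N$ in our chart. This holds for normal coordinates on a symmetric space. Since
$\xi^\perp/\xi$ is now a line, all polarizations vanish. By Lemma~\ref{alg}(i), a
multipole is simply a harmonic $T_oN$-valued function $\Phi_1$.

\begin{defn}
A \emph{conformal completion} of an end is a smooth structure on
$\{r>R\}\cup\{\Lambda\}$, where $\Lambda$ is the point at infinity, with a smooth
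function $\Omega$ which is positive away from $\Lambda$. We require that
$\bar g=\Omega^2g$ extends to a smooth Riemannian metric, and that $\Omega=0$,
$d\Omega=0$ and $\nabla^2\Omega=2\bar g$ at $\Lambda$. The \emph{Geroch--Hansen
moments} are the moments $P_j(\Lambda)$ of $\phi=\Omega^{-1/2}\Phi$ for the metric
$\bar g$.
\end{defn}

The next lemma is the algebraic transformation law of~\cite{CDS}, in the case found
by Geroch~\cite{Ge}. We include the short verification.

\begin{lemma}\label{ricci}
Let $\pd_\gamma$ denote the derivative at $s=0$ along the metrics $e^{2sf}\bar g$,
where $\gamma=df$, and regard the $P_j$ as density-valued. Then
$\pd_\gamma P_j=c_j\,\pi(\gamma\otimes P_{j-1})$, with $c_j=j(\frac12-j)$.
\end{lemma}
\begin{proof}
For a symmetric trace-free $j$-tensor $T$ of weight $-\frac12$, the variation of
$\pi\nabla$ sends $T$ to $(-\frac12-2j)\pi(\gamma\otimes T)$. Also
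$\pd_\gamma\pi\Ric=-\pi\nabla\gamma$. Differentiate the recurrence and use induction.
The terms in $\nabla\gamma$ cancel, and what is left is
$(c_j-\frac12-2j)\pi(\gamma\otimes P_j)=c_{j+1}\pi(\gamma\otimes P_j)$.
\end{proof}

\begin{thm}\label{geroch}
\textup{(i)} Every end has an analytic conformal completion, on which $\phi$ is
analytic.

\textup{(ii)} In any conformal completion $\phi$ is smooth. After an isometric
identification of the tangent space at $\Lambda$ with $\R^3$, the series
\begin{equation}\label{series}
\sum_{j\geq0}\frac1{j!}\,P_j(\Lambda)(y,\ldots,y)\,r^{-2j-1}
\end{equation}
is a translate of the multipole of the end.

\textup{(iii)} Ends with the same Geroch--Hansen moments are isometric near infinity,
by a map which intertwines the fields $\Phi$. A sequence of symmetric trace-free
$T_oN$-valued tensors $P_j$ is the sequence of moments of an end if and only if
$|P_j|\leq CA^jj!$ for some $C$ and $A$.
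\end{thm}
\begin{proof}
(i) By Theorem~\ref{main}, it suffices to find one end with a given multipole
$\Phi_1$ which has such a completion. Write $y=r\theta$. A \emph{Laurent field} is a
series $\sum_{w\geq1}r^{-w}f_w(\theta)$, where $f_w$ has spin at most $w$ and
$|f_w|\leq CA^w$. It has order $\sigma$ precisely when each $f_w$ has spin at most
$w-\sigma$. Call it \emph{even} or \emph{odd} according to the parity of its Cartesian
components under $(r,\theta)\mapsto(-r,-\theta)$. Cartesian derivatives preserve
parity, and $\Phi_1$ is odd of order $1$.

By~\eqref{cas}, $r^2\Delta$ multiplies a term of degree $\ell$ in $r^{-w}f_w$ by
$(w+\ell)(w-\ell-1)$. This integer is nonzero for even fields, where $w\equiv\ell$
modulo $2$, and for scalar fields of order $3$. The component $\cQ_h$ of $\cQ$ is even
in $\Phi$, and the component $\cQ_\Phi$ is odd. So we can solve
\[
\Delta h_2=\cQ_h(0,\Phi_1),\qquad\Delta\Phi_3=\cQ_\Phi(h_2,\Phi_1)
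\]
term by term, with $h_2$ even of order $2$ and $\Phi_3$ odd of order $3$. For
$u_0=(h_2,\Phi_1+\Phi_3)$, the field $r^2(\cQ(u_0)-\Delta u_0)$ has order $4$.

Apply Proposition~\ref{exist} with $\sigma=\frac72$. In Proposition~\ref{green} we then
have $c<0$ and $T=\infty$, so $G_\sigma$ integrates from infinity along rays. The same
estimates therefore hold for fields holomorphic in $r$ on $|r|>1$, with suprema taken
also over $\arg r$. The iteration preserves the closed subspace in which $h$ is even
and $\Phi$ is odd. By Cauchy's inequalities, the solution is a Laurent field. Moreover
$h$ is even of order $2$, and $\Phi-\Phi_1$ is odd of order $3$. Since $Z$ has order
$3>\nu+1$, it vanishes, and we have an end with multipole $\Phi_1$.

Put $x=y/r^2$ and $\Omega=|x|^2$. Inversion commutes with rotations, so
\[
\bar g=dx^2+\textstyle\sum_{w\geq2}|x|^wb_w(\theta),
\]
where $b_w$ has spin at most $w-2$. Its components are spherical harmonics of degrees
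at most $w$ and congruent to $w$ modulo $2$. So $|x|^wb_w$ is a polynomial in $x$, and
the exponential bounds make $\bar g$ analytic at $x=0$. In the same way $\phi=r\Phi$ is
analytic, and $\phi-r\Phi_1$ is divisible by $|x|^2$.

(ii) First use the completion just constructed. Define the \emph{depth} of a
homogeneous polynomial field in $x$ to be its degree minus its largest spin. The depth
of a product is at least the sum of the depths. A factor $x$ raises the depth by one,
and $\pd$ lowers it by at most one. If the depth exceeds the rank, there is no
spherical harmonic of top degree, so the field is divisible by $|x|^2$.

Now $\bar g-dx^2$ has depth at least $2$. If $\Gamma$ denotes the Christoffel symbols,
it follows that $\bar g(x,x)-|x|^2$, $\Gamma(x,x)$ and $\Ric(x,x)$ have depths at least
$4$, $3$ and $2$. So all three vanish on the complex null cone. Thus, for null $\xi$,
the line $s\mapsto s\xi$ is an affinely parametrized null geodesic on which
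$\Ric(\xi,\xi)=0$. Contracting the recurrence with $\xi$ gives
\[
P_j(\Lambda)(\xi,\ldots,\xi)=\frac{d^j}{ds^j}\phi(s\xi)\Big|_{s=0}.
\]
Here we may replace $\phi$ by $r\Phi_1$. This is the Kelvin transform of $\Phi_1$, so
its Taylor coefficients in $x$ are trace-free. Hence~\eqref{series} equals $\Phi_1$.

Next take any other completion. The identity map between the two is a homeomorphism
which is conformal away from $\Lambda$, and so it is $1$-quasiconformal. Such a map
between smooth Riemannian manifolds is a smooth conformal diffeomorphism~\cite{LF}. The
new conformal factor is therefore $e^f\Omega$ with $f$ smooth, and the normalization
forces $f(\Lambda)=0$.

Let $\gamma=df(\Lambda)$, and let $\psi_s(x)=\sum P_j(\Lambda)(x,\ldots,x)/j!$ be the
formal series for the factor $e^{sf}\Omega$. By Lemma~\ref{ricci},
\[
\pd_s\psi_s\equiv-\tfrac12\gamma(x)(2x\cdot\pd_x+1)\psi_s\pmod{|x|^2}.
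\]
On the other hand, $\pd/\pd y^i$ acts on Kelvin transforms as $-x_i(2x\cdot\pd_x+1)$
modulo $|x|^2$. So the new series~\eqref{series} is $\Phi_1(y+\gamma/2)$.

(iii) The series~\eqref{series} converges near infinity precisely when the stated bound
holds. Now use (ii), Theorem~\ref{main}, and the end constructed in (i).
\end{proof}

\section{Scope of the classification}\label{s7}

\subsection{Vacuum fields in four dimensions}
Write a stationary metric as $-F(dy^0+\alpha)^2+F^{-1}g$, and define the twist
potential $\psi$, vanishing at infinity, by $d\psi=F^2{*}d\alpha$. The vacuum equations
say that $(F,\psi)$ is a harmonic map to the half-plane with metric
$(dF^2+d\psi^2)/2F^2$, and that $\Ric(g)$ is the pullback of this metric~\cite{Ha}.
Hansen's potentials
\[
\Phi_M=(F^2+\psi^2-1)/4F,\qquad\Phi_S=\psi/2F
\]
form a chart at $(1,0)$. They change sign under the isometry
$F+i\psi\mapsto(F+i\psi)^{-1}$, so Theorem~\ref{geroch} applies. If the monopole of
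$\Phi_S$ vanishes, the closed form $F^{-2}{*}d\psi$ is $O(r^{-3})$. Integration from
infinity then recovers $\alpha=O(r^{-2})$. Otherwise that monopole is a NUT charge.

Thus stationary asymptotically flat vacuum fields are determined near infinity by their
mass and angular momentum moments. These are arbitrary, apart from the bound $CA^jj!$
and the vanishing of the angular momentum monopole. This proves both of Geroch's
conjectures.

\subsection{Einstein--Maxwell fields}
The stationary Einstein--Maxwell equations reduce in the same way, with
$N=SU(2,1)/S(U(1,1)\times U(1))$. Many Kaluza--Klein and supergravity models lead to
other symmetric spaces~\cite{BMG}. We never used the signature of $g_N$, so
Theorem~\ref{geroch} covers all of these. The moments do not depend on the choice of odd
chart with given differential, since a change of chart alters $\phi$ by a multiple of
$\Omega$.

\subsection{Higher dimensions}
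Take $k=1$, with $N$ a point. As an $O(n-2)$-module, the space of polarizations is
$\C\oplus\C^{n-2}\oplus S^2_0\C^{n-2}$. Evaluation of highest weight vectors, as in
Lemma~\ref{alg}, shows that each summand contributes at most one family of moments. They
are represented by
\[
h^{00}=M^L\pd_Lr^{-\nu},\qquad h^{0i}=S^{i|L}\pd_Lr^{-\nu},\qquad
h^{ij}=W^{ij|L}\pd_Lr^{-\nu}.
\]
Here $L$ is a multi-index of length $\ell$, and the tensors are trace-free, with Young
diagrams $(\ell)$, $(\ell,1)$ and $(\ell,2)$. The last family exists only for $n\geq4$.
By Theorem~\ref{main}, these three families classify stationary vacuum ends, subject
only to an exponential bound. Taking $k\geq2$ gives the corresponding result for
translation invariant ends, such as those of black strings and branes.

\subsection{Ricci-flat ALE ends}
Take $k=0$ and $n\geq4$, with $N$ a point. Only the family $W$ remains. Every step in
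the proof of Theorem~\ref{main} can be made equivariant under a finite subgroup of
$O(n)$. So if such a group acts freely on the sphere, the Ricci-flat ends asymptotic to
the quotient cone are classified by its invariant multipoles.

\end{document}
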